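# The Airy line ensemble at the facet edge of non-integrable crystal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferrari, Prähofer and Spohn predicted that the ledge bordering a crystal facet has universal Airy fluctuations. We prove this for volume-tilted step models with arbitrary log-concave kink weights and convex, repulsive, short-range interactions between steps. The top steps converge to the Airy line ensemble, with the predicted scaling constants and with convergence of moments. The number of steps may diverge at any rate, so macroscopic crystals are included. Examples include a Solid-On-Solid meniscus and the Discrete Gaussian staircase, at every temperature.

## 1. Introduction

### 1.1. The problem and previous results

Next to a facet, a crystal surface is an array of ordered steps, pressed together by a volume constraint. Ferrari, Prähofer and Spohn [FPS] imposed the constraint through a Lagrange multiplier $\lambda$. In two free-fermion models they found that the outermost step has Airy fluctuations of size $\lambda^{-1/3}$. They claimed that their scaling form "is universal within the class of surface models with short range interactions". Ferrari and Shlosman [FSh] conjecture the same for the 3D Ising model.

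The best previous results are of three kinds.

* **Exactly solvable surfaces.** Airy limits are known for plane partitions [FSp], lozenge tilings of polygons [AH2] and, recently, alternating sign matrices [Lia]. See also [6V] for the domain-wall six-vertex model.
* **Area-tilted walks, in an iterated limit.** Ioffe, Velenik and Wachtel [IVW] showed that a *fixed* number $n$ of ordered walks with a common area tilt $\lambda\to0$ converges to the Dyson Ferrari–Spohn diffusion. As $n\to\infty$, that determinantal diffusion converges to the Airy$_2$ process [FSh] and to the Airy line ensemble [DS]. For the walks, this covers only an unspecified, slowly growing $n$. Hegde, Kim and Serio [HKS] allow $n\le\lambda^{-\delta}$ for a small $\delta$, but with geometrically growing tilts, where the limit is different.
* **Dilute walks without a tilt.** Denisov, FitzGerald and Wachtel [DFW] obtain the Airy line ensemble for general ordered walks whose number grows more slowly than the $3/50$ power of their length.

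A macroscopic crystal has of order $\lambda^{-1}$ steps, each of length of order $\lambda^{-1}$. In its bulk the steps are at lattice distance from one another and cannot be replaced by Brownian motions. To our knowledge, no Airy limit was known in this regime outside exactly solvable models.

### 1.2. Model and result

A function $f:\mathbb Z\to[0,\infty)$ is *log-concave* if its support is an interval and $f(d-1)f(d+1)\le f(d)^2$ for all $d$. A function $U:\mathbb Z\to[0,\infty]$ is *convex* if $e^{-U}$ is log-concave. We fix the following data.

**(H1)** A log-concave probability $p$ on $\mathbb Z$, and a slope $\theta$ in the interior of the convex hull of its support.

**(H2)** Convex nonincreasing functions $U_{r,u}:\mathbb Z\to[0,\infty]$, for $r\ge1$ and $u\in\{-1,0,1\}$, such that
$$\bar U(g):=\sum_{r,u}U_{r,u}(g)=o(g^{-2})\qquad(g\to+\infty).$$

**(H3)** $U_{1,0}\not\equiv0$. Moreover, either $U_{1,0}(-1)=\infty$ (the *ordered case*), or $U_{r,u}\equiv0$ for all $r\ge2$.

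Let $p_\theta(d)\propto e^{zd}p(d)$ be the exponential tilt of $p$ with mean $\theta$, and let $\sigma^2$ be its variance. This tilt exists and has exponential tails, because the Laplace transform of a log-concave law has an open domain.

The parameters are the number of lines $n$, the circumference $T$, and tilts $0<\lambda_1\le\dots\le\lambda_n$. Put $\theta_T=\lfloor\theta T\rfloor/T$. A configuration consists of lines $x_1,\dots,x_n:\mathbb Z\to\mathbb Z$ with
$$x_i(t+T)=x_i(t)+\theta_TT,\qquad x_i(t)\ge\theta_Tt .$$
Its probability is proportional to
$$W(x)=\prod_{t=0}^{T-1}\prod_{i=1}^n p\big(x_i(t+1)-x_i(t)\big)\exp\Big(-\lambda_ix_i(t)-\sum_{j>i}\sum_uU_{j-i,u}\big(x_i(t)-x_j(t+u)\big)\Big).$$
The floor makes the total weight and all moments finite. For large $T$ the total weight is positive, as widely spaced translates of $\lceil\theta_Tt\rceil$ show.

Let $X$ be a sample, interpolated linearly in $t$. For $\lambda>0$ define
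$$\ell=\Big(\frac{\sigma^2}{2\lambda}\Big)^{1/3},\qquad \tau=\frac{2\ell^2}{\sigma^2},\qquad\text{so that}\quad\lambda\ell\tau=1,$$
and
$$Y_k(t)=\frac{X_k(\tau t)-\theta_T\tau t-\mathbb EX_1(0)}{\ell}.\tag{1}$$

Let $\mathcal A=(\mathcal A_k)_{k\ge1}$ be the stationary Airy line ensemble [PS, CH]. Thus $\mathcal A_1$ is the Airy$_2$ process, and $\mathcal A_1(0)$ has the GUE Tracy–Widom law.

**Theorem 1.** *Assume (H1)–(H3). Take any sequence of parameters such that, with $\lambda=\lambda_1$,*
$$n\to\infty,\qquad\lambda\to0,\qquad T\lambda^{2/3}\to\infty,\qquad\lambda_k/\lambda\to1\ \text{ for each fixed }k .$$
*Then*
$$(Y_k)_{k\ge1}\ \Longrightarrow\ \big(\mathcal A_k-\mathbb E\mathcal A_1(0)\big)_{k\ge1}$$
*uniformly on compact subsets of $\mathbb N\times\mathbb R$. All joint moments of finitely many values $Y_k(t)$ converge. In particular,*
$$\ell^{-2}\operatorname{Var}\big(X_1(\tau t)-X_1(0)\big)\to\operatorname{Var}\big(\mathcal A_1(t)-\mathcal A_1(0)\big).\tag{2}$$

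Formula (2) is the scaling form predicted in [FPS], including its constants. No relation between $n$ and $\lambda$ is assumed. There is also no upper bound on $T$. By a diagonal argument, the weak convergence therefore holds for any infinite-length limit ($T\to\infty$ first) of these measures.

The theorem concerns steps without overhangs, with the volume fixed through a Lagrange multiplier. It does not settle the conjecture for the 3D Ising model itself.

### 1.3. Examples

Write $g_+=\max(g,0)$ and $g_-=\max(-g,0)$.

**(a) Terrace–ledge–kink models.** Take $U_{1,0}=\infty\cdot\mathbf 1_{g\le0}$, no other interaction, and $\lambda_i=\lambda$. These are the ordered walks of [IVW] on a cylinder, with any log-concave step law. Weak ordering is also allowed. So are the geometric tilts $\lambda_i=\lambda b^{i-1}$ of [CIW, HKS], when $b\downarrow1$ at any rate.

**(b) The Solid-On-Solid meniscus.** Fix any $\beta>0$. Consider the usual $(2+1)$-dimensional SOS model above a floor, in a field:
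$$\phi:\mathbb Z_T\times\{1,\dots,n\}\to\mathbb Z_{\ge0},\qquad \mathbb P(\phi)\propto\exp\Big(-\beta\sum|\nabla\phi|-\lambda\sum\phi\Big).$$
Put boundary height $0$ on row $n+1$ and boundary height $M\to\infty$ on row $0$. No monotonicity is imposed on $\phi$.

Write $|g|=g+2g_-$ for the gradients between rows. The linear parts telescope to a constant. So the rows of $\phi$ form our model, with $\theta=0$, $p(d)\propto e^{-\beta|d|}$ and $U_{1,0}(g)=2\beta g_-$. The rows next to the high boundary converge to the Airy line ensemble.

**(c) Discrete Gaussian and $|\nabla h|^q$ staircases.** Fix $q\ge1$ and $\beta>0$. Let $h:\mathbb Z_T\times\mathbb Z\to\{0,\dots,n\}$ be nonincreasing in its second variable $y$, equal to $n$ for $y\le0$, and equal to $0$ for large $y$. Give it weight $\exp(-\beta\sum|\nabla h|^q-\lambda\sum_{y\ge1}h)$. Its level lines are $x_i(t)=\max\{y:h(t,y)\ge i\}$.

For integers $m\ge0$ we have $m^q=m+\sum_{r\ge1}c_r(m-r)_+$, where $c_r=(r+1)^q-2r^q+(r-1)^q\ge0$. For $r\ge0$ we also have
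$$\big(h(t',y')-h(t,y)-r\big)_+=\#\{i:\ x_i(t)<y,\ y'\le x_{i+r}(t')\}.$$
Summing over edges gives our model with $\theta=0$, $p(d)\propto e^{-\beta|d|}$ and
$$U_{r,\pm1}(g)=\beta c_rg_-,\qquad U_{r,0}(g)=\beta c_r(1-g)_++\infty\cdot\mathbf 1_{g<0}.$$
So the level lines bordering the facet $\{h=0\}$ converge to the Airy line ensemble.

### 1.4. Method and inputs

We start from an idea of Chen and Lubetzky [CL]. They avoid analysing the interaction between neighbouring level lines by proving two stochastic bounds. For the upper bound they condition on the lower lines and discard the upper ones by FKG. For the lower bound they do the reverse. The bounds match because of a separation of scales.

Here neighbouring lines live on the same scale, but the idea applies twice.

1. Discarding the lines above, and then the lines below, shows that each gap has order exactly $\ell$ (Proposition 6). In particular, lines do not pin to each other.
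2. Discarding the top line and inserting a bottom line traps line $k+1$ of a perturbed system between lines $k+1$ and $k$ of the original system. These bounds match as $k\to\infty$, because deep gaps are much smaller than $\ell$ (Lemma 9).

The second comparison bounds the response of the top line to a change in its tilt. By the fluctuation–response identity, it therefore bounds the covariances of that line.

To identify the limit we use a theorem of Aggarwal and Huang. A strictly ordered family of continuous curves $(\mathcal L_k)_{k\ge1}$ on $\mathbb R$ is *Brownian Gibbs* if the following holds. Given everything else, any finite block of curves on a bounded interval has the law of independent standard Brownian bridges, conditioned to keep the whole family ordered.

**Theorem A** ([AH1]). *Let $\mathcal L$ be Brownian Gibbs. Suppose that for each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that*
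$$\mathbb P\big(|\mathcal L_1(t)+2^{-1/2}t^2|\le\varepsilon t^2+C_\varepsilon\big)\ge1-\varepsilon\qquad\text{for all }t\in\mathbb R.$$
*Then $(\sqrt2\,\mathcal L_k(t)+t^2)_{k,t}$ has the law of $(\mathcal A_k(t)+S+S't)_{k,t}$, where $(S,S')$ is independent of $\mathcal A$.*

The other inputs are classical: the FKG and four functions inequalities [FKG, AD], Strassen's coupling theorem, the local limit theorem, the invariance principle for bridges [Lig], and the mean and variance of the counting function of the Airy point process [So].

## 2. Convex gradient measures

Let $V$ be a finite set. Consider a weight on $\mathbb Z^V$ that is a finite product
$$W(x)=\prod_ef_e(x_{a_e}-x_{b_e})$$
with each $f_e$ log-concave. Each factor, and hence $W$, satisfies
$$W(x\vee y)\,W(x\wedge y)\ge W(x)\,W(y).$$
Fix $o\in V$, and assume that $W$ has finite positive mass on $\{x_o=0\}$. We call its normalisation on that set a *convex gradient measure*.

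Our model is such a measure. Take $V=(\{1,\dots,n\}\times\{0,\dots,T-1\})\cup\{o\}$, and regard the floor and the tilts as functions of $x_i(t)-x_o$.

The four functions theorem says that if nonnegative functions satisfy $F_1(x)F_2(y)\le F_3(x\vee y)F_4(x\wedge y)$ for all $x,y$, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$. This theorem and the FKG inequality extend from finite boxes to $\mathbb Z^V$ by truncation. So increasing functions are positively correlated under a convex gradient measure. In particular:

**(Mon)** Reweighting a convex gradient measure by a nonincreasing function lowers it in the stochastic order $\preceq$. Reweighting it by a nondecreasing function raises it.

Log-concavity of height differences, in part (b) below, goes back to Sheffield [Sh].

**Lemma 2.** *Let $X$ be sampled from a convex gradient measure, and let $a,b,v\in V$.*

*(a) $\operatorname{Var}(X_a-X_b)\le\operatorname{Var}(X_a-X_v)+\operatorname{Var}(X_v-X_b)$.*

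*(b) The mass function $\pi$ of $X_a-X_b$ is log-concave. If $f(x_a-x_b)$ is one of the factors of $W$ and $f(d)>0$, then*
$$\pi(d-1)\pi(d+1)\le\frac{f(d-1)f(d+1)}{f(d)^2}\,\pi(d)^2 .$$

*Proof.* (a) The weight $W$ is invariant under adding constants. So the field $X-X_v$ has the convex gradient law pinned at $v$. FKG gives $\operatorname{Cov}(X_a-X_v,X_b-X_v)\ge0$, which is the claim.

(b) We may assume $a\neq b$. Let $W'$ be $W$ with the factor $f$ removed, and let $\kappa(d)$ be the sum of $W'$ over $\{x_a=d,\ x_b=0\}$. For $d<d'$, apply the four functions theorem to the restrictions of $W'$ to the four sets on which $(x_a,x_b)$ equals
$$(d',0),\qquad(d+1,1),\qquad(d',1),\qquad(d+1,0).$$
By invariance under constants, this gives $\kappa(d')\kappa(d)\le\kappa(d'-1)\kappa(d+1)$.

Applied to a trivial factor $f\equiv1$, this shows that $\pi$ is log-concave. In general $\pi\propto f\kappa$. If $f(d-1)f(d+1)>0$, then $\kappa$ is finite at $d-1$, $d$ and $d+1$, and the stated inequality follows. Otherwise its left side vanishes. ∎

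**Lemma 3.** *Let $D,D_1,D_2,\dots$ be integer random variables with log-concave laws, and let $j\ge1$.*

*(a) For all $c\in\mathbb R$, $\ \|D-c\|_j\le C_j(1+\mathbb E|D-c|)$.*

*(b) Suppose $\ell_N\to\infty$ and $D_N/\ell_N\Rightarrow\gamma$ in $[-\infty,\infty]$. If $\mathbb P(\gamma\in\mathbb R)>0$, then every moment of $D_N/\ell_N$ is bounded in $N$. If $\mathbb P(\gamma=0)>0$, then $\gamma=0$ almost surely.*

*Proof.* Let $\pi$ be the mass function of $D$, with maximum $M=\pi(d_0)$, and let $L=\lceil e/M\rceil$. Unimodality gives $\pi(d_0\pm L)\le1/L\le M/e$. Log-concavity then gives $\pi(d)\le Me^{1-|d-d_0|/L}$ for all $d$. Hence $\|D-\mathbb ED\|_j\le C_j/M$. So for every bounded interval $I$,
$$\mathbb P(D\in I)\,\|D-\mathbb ED\|_j\le C_j(1+|I|).\tag{3}$$

For (a), take $I$ centred at $c$ with radius $2\mathbb E|D-c|$, and use Markov's inequality.

For the first part of (b), take $I=[-R\ell_N,R\ell_N]$ with $R$ large. By (3), the centred moments of $D_N/\ell_N$ are bounded. The means are then bounded too, since $\mathbb P(D_N\in I)$ stays bounded away from zero.

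If $\gamma$ has an atom at $0$, we may take $R$ arbitrarily small. Then $\operatorname{Var}(D_N/\ell_N)\to0$, so $\gamma$ is constant. ∎

## 3. Regularity, uniformly in the number of lines

In Sections 3 and 4 we consider a slightly more general sequence of parameters, indexed by $N$. Call it *admissible* if
$$n\to\infty,\qquad\lambda\to0,\qquad T/\tau\to\infty,\qquad\lambda_k/\lambda\to\alpha_k\in(0,\infty)\ \text{ for each }k.$$
The centring constant in (1) plays no role in these two sections. All estimates are for large $N$.

**Lemma 4.** *There is a constant $C=C(p,\theta)$ such that the following hold for all $t,t'\in\mathbb R$.*

*(a) The laws of the vectors $(Y_k(t))_k$ and $(Y_k(0))_k$ can be coupled so that corresponding coordinates differ by at most $C/\ell$ in $L^1$.*

*(b) For every $k\le n$, $\ \mathbb E|Y_k(t)-Y_k(t')|^4\le C|t-t'|^2$.*

*Proof.* Write $\tilde X_k(t)=X_k(t)-\theta_Tt$. Let $E_z$ be the increasing event that $\tilde X_i(t)\ge z$ for all $i$ and all integers $t$.

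Fix $t_0\in\mathbb Z$, and let $z\in[0,1)$ be the fractional part of $\theta_Tt_0$. Horizontal and vertical translations multiply $W$ by constants. Hence $X'=X(\cdot+t_0)-\lfloor\theta_Tt_0\rfloor$ has law $\mathbb P(\cdot\mid E_z)$, and $X+1$ has law $\mathbb P(\cdot\mid E_1)$. By (Mon),
$$X\preceq X'\preceq X+1 .$$
In a coupling with $X\le X'$, each coordinate therefore differs by at most $1$ in $L^1$. This proves (a) when $\tau t\in\mathbb Z$. It also shows that
$$|\mathbb E\tilde X_k(t)-\mathbb E\tilde X_k(t')|\le2\qquad(t,t'\in\mathbb Z).\tag{4}$$

Next let $D=X_k(t+1)-X_k(t)$, with mass function $\pi$. Since $p$ is summable, it is not a geometric sequence on all of $\mathbb Z$. So there are $d$ and $\rho<1$ with $p(d)>0$ and $p(d-1)p(d+1)\le\rho^2p(d)^2$. Lemma 2(b) gives $\pi(d-1)\pi(d+1)\le\rho^2\pi(d)^2$.

If $\pi(d)=0$, then $\pi$ is supported on one side of $d$. Otherwise one of the two ratios $\pi(d\pm1)/\pi(d)$ is at most $\rho$, and $\pi$ decays geometrically on that side. In both cases,
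$$\min\{\mathbb E(D-d)_+,\ \mathbb E(D-d)_-\}\le\sum_{i\ge1}i\rho^i .$$
By (4), $|\mathbb ED|\le C$. Hence $\mathbb E|D|\le C$, and Lemma 3(a) gives $\operatorname{Var}D\le C$.

Lemma 2(a) now yields $\operatorname{Var}(X_k(t)-X_k(t'))\le C|t-t'|$ for integers $t,t'$. With (4) and Lemma 3(a), this gives
$$\mathbb E|\tilde X_k(t)-\tilde X_k(t')|^4\le C|t-t'|^2 .$$
Linear interpolation extends this bound to real times. Since $\tau=2\ell^2/\sigma^2$, part (b) follows. Part (b) then extends (a) to all real $t$. ∎

## 4. Resampling and the gaps

### 4.1. The local limit

Fix a block of indices $K=\{k,\dots,k'\}$ and real numbers $a<b$. Put $a_N=\lceil\tau a\rceil$ and $b_N=\lfloor\tau b\rfloor$. For large $N$ we have $n>k'$ and $b_N-a_N<T-2$.

Let $\mathcal F$ be generated by all variables except the $X_i(t)$ with $i\in K$ and $a_N<t<b_N$, and their periodic copies. Given $\mathcal F$, these variables are independent $p$-walk bridges reweighted by a product $\Lambda R^+R^0R^-$. The factors are as follows.

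* $\Lambda=\exp\big(-\sum_{i\in K}\lambda_i\sum_t(x_i(t)-\bar x_i(t))\big)$, where $\bar x_i$ is the chord joining the endpoints of line $i$.
* $R^+$ contains the interactions with lines of index less than $k$.
* $R^0$ contains the interactions within $K$.
* $R^-$ contains the interactions with lines of index greater than $k'$, and the indicator of the floor constraint.

Only terms involving a resampled variable are included. The three factors $R^+,R^0,R^-$ lie in $[0,1]$. In the resampled variables, $R^+$ is nonincreasing and $R^-$ is nondecreasing. So by (Mon), whenever the modified weight is summable,
$$\text{deleting }R^+\text{ raises the conditional law, and deleting }R^-\text{ lowers it.}\tag{5}$$

The next lemma follows the standard scheme of [CH]. The conversion of an area tilt into a parabola is as in [DS].

**Lemma 5.** *Take a deterministic sequence of configurations of positive weight, rescaled as in (1) with arbitrary centring constants. Suppose that each line $i\in\{k-1,\dots,k'+1\}$ converges uniformly on $[a,b]$ to a continuous function $f_i$. We set $f_0=+\infty$, and we allow $f_{k'+1}\equiv-\infty$. Assume that*
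$$f_{k-1}>f_k>\dots>f_{k'+1}\ \text{ at }a\text{ and at }b,\qquad f_{k-1}>f_{k'+1}\ \text{ on }[a,b].$$
*Then the conditional law of the rescaled lines in $K$ converges weakly to the law of*
$$B_i(t)-\alpha_i(t-a)(b-t),\qquad i\in K,$$
*conditioned to be strictly ordered and to lie strictly between $f_{k'+1}$ and $f_{k-1}$. Here the $B_i$ are independent Brownian bridges of variance $2$ per unit time, from $f_i(a)$ to $f_i(b)$.*

*If $R^+$ is deleted, the same holds with $f_{k-1}=+\infty$ and no assumption on line $k-1$. If $R^-$ is deleted, it holds with $f_{k'+1}=-\infty$ and no assumption on line $k'+1$. The modified weights are summable for large $N$.*

*Proof.* **The free bridges.** Replacing $p$ by $p_\theta$ does not change a bridge law. The bridges have length $L\sim(b-a)\tau$ and displacement $\theta L+O(\sqrt L)$. By the invariance principle [Lig], their rescaled versions converge to $(B_i)$.

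By the local limit theorem, the increments in each half of a bridge have bounded density with respect to independent $p_\theta$ increments. Since $p_\theta$ has exponential tails, Doob's inequality and Cauchy–Schwarz give, for every $c>0$,
$$\limsup_N\ \mathbb E_{\rm bridge}\exp\Big(c\max_t|x_i(t)-\bar x_i(t)|/\ell\Big)<\infty .$$

**The area factor.** Since $\lambda_i\ell\tau\to\alpha_i$, the last bound shows that $\Lambda$ is bounded in $L^2$ for large $N$. This also proves the claim about summability. Jointly with the bridges, $\Lambda$ converges to
$$\exp\Big(-\sum_i\alpha_i\int_a^b(B_i-\mathbb EB_i)\,dt\Big).$$
By the Cameron–Martin formula, this weight shifts $B_i$ by $-\alpha_i(t-a)(b-t)$.

**The interactions.** Realise the convergence of the bridges almost surely. Let $O$ be the event that $f_{k-1}>B_k>\dots>B_{k'}>f_{k'+1}$ on $[a,b]$. By our assumptions and the support theorem for Brownian bridge, $\mathbb P(O)>0$. It remains to show that $R^+R^0R^-\to\mathbf 1_O$ almost surely.

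On $O$ there is $\delta>0$ such that, for large $N$, every interaction term has argument at least $\delta\ell$. For lines $k-1,\dots,k'+1$ this follows from uniform convergence to continuous limits. More distant lines interact with $K$ only in the ordered case, and then they are at least as far away. The total interaction is therefore at most
$$2|K|(b-a)\tau\,\bar U(\lfloor\delta\ell\rfloor),$$
which tends to $0$ by (H2). If $R^-$ is present, the floor constraint holds because the resampled lines lie above line $k'+1$. So the product tends to $1$ on $O$.

Suppose instead that two consecutive limiting curves are in strictly the wrong order somewhere. Then for some $\delta>0$ and large $N$, the product is at most $\exp(-U_{1,0}(-\lfloor\delta\ell\rfloor))$. This tends to $0$, because $U_{1,0}$ is convex, nonincreasing and nonconstant.

The remaining possibility is that two consecutive curves touch without crossing. This has probability zero. Indeed, one of the two curves is a bridge. Write it as $\zeta\,(t-a)(b-t)$ plus an independent process, with $\zeta$ a nondegenerate Gaussian. Since the endpoints are strictly ordered, given everything else at most one value of $\zeta$ makes the minimum of the difference exactly zero.

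The same argument applies when $R^+$ or $R^-$ is deleted. ∎

### 4.2. The gaps have order $\ell$

Let $G_k=Y_k(0)-Y_{k+1}(0)$.

**Proposition 6.** *Along an admissible sequence, for each fixed $k$, every moment of $G_k$ is bounded, and every limit point of $G_k$ is almost surely positive.*

*Proof.* By Lemma 4(b) and Kolmogorov's criterion, each process $Y_k-Y_k(0)$ is tight. So any subsequence has a further subsequence along which, jointly for all $k$,
$$Y_k-Y_k(0)\to Z_k\ \text{ locally uniformly},\qquad G_k\to\gamma_k\in[-\infty,\infty].$$
By Skorokhod's theorem we may assume that the convergence is almost sure, on a space carrying the full configurations. By Lemmas 2(b) and 3(b), it suffices to prove that $0<\gamma_k<\infty$ almost surely.

**Step 1: $\gamma_k\ge0$.** If $U_{1,0}$ takes the value $\infty$, then $X_k-X_{k+1}$ is bounded below by a constant, and we are done.

Otherwise choose $d$ with $c:=U_{1,0}(d)-U_{1,0}(d+1)>0$. By convexity, $U_{1,0}(g)-U_{1,0}(g+1)\ge c$ for all $g\le d$. Let $J$ be the number of integers $t\in[0,T)$ with $X_k(t)-X_{k+1}(t)\le d$.

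Raising lines $1,\dots,k$ by one unit is an injection on configurations. It multiplies the weight by at least $\exp(cJ-T\sum_{i\le k}\lambda_i)$. This quantity therefore has expectation at most $1$, and Jensen's inequality gives
$$\frac{\mathbb EJ}{T}\le\frac1c\sum_{i\le k}\lambda_i\to0 .$$
So there are times $t_N$ with $\mathbb P(X_k(t_N)-X_{k+1}(t_N)\le d)\to0$. Lemma 4(a) then gives $\gamma_k\ge0$.

**Step 2: $\gamma_k<\infty$, by discarding the lines above.** Suppose not. By Lemma 3(b) and Step 1, $\gamma_k=+\infty$ almost surely. Put
$$\Delta_N=Y_k(0)-\tfrac12\big(Y_k(-1)+Y_k(1)\big),$$
and let $\Delta$ be its limit. By Lemma 4, $\Delta_N$ is bounded in $L^4$ and $\mathbb E\Delta_N\to0$. So $\mathbb E\Delta=0$.

Now resample line $k$ on $[-1,1]$ with $R^+$ deleted. After centring the configuration at $Y_k(0)$, line $k+1$ tends uniformly to $-\infty$. By Lemma 5, the resampled value of $\Delta_N$ converges in law to a Gaussian $\xi$ with mean $-\alpha_k$.

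Let $\varphi$ be bounded, continuous and nondecreasing. By (5),
$$\limsup_N\mathbb E[\varphi(\Delta_N)\mid\mathcal F]\le\mathbb E\varphi(\xi)\quad\text{almost surely.}$$
The reverse Fatou lemma gives $\Delta\preceq\xi$. Hence $\mathbb E\Delta\le-\alpha_k<0$, a contradiction.

**Step 3: $\gamma_k>0$, by discarding the lines below.** By Steps 1 and 2, each $Y_i-Y_1(0)$ converges locally uniformly to a continuous function $f_i$. By Lemma 4(a), $f_i(t)-f_{i+1}(t)$ has the law of $\gamma_i$ for each fixed $t$.

Suppose that $k$ is the smallest index with $\mathbb P(\gamma_k=0)>0$. Lemma 3(b) gives $\gamma_k=0$ almost surely. By minimality, $f_{k-1}>f_k$ at the times $-1,0,1$ almost surely, where $f_0=+\infty$.

Resample line $k$ on $[-1,1]$ with $R^-$ deleted. By Lemma 5 it converges to a Brownian bridge with a parabolic drift, conditioned to stay below $f_{k-1}$. Call this process $B$. Since $f_{k+1}(0)=f_k(0)<f_{k-1}(0)$, the event $B(0)>f_{k+1}(0)$ has positive probability given $(f_i)$.

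Take $\varphi(x)=\min(x_+,1)$. By (5), almost surely,
$$\liminf_N\mathbb E[\varphi(G_k)\mid\mathcal F]\ \ge\ \mathbb E\big[\varphi\big(B(0)-f_{k+1}(0)\big)\,\big|\,(f_i)\big]>0 .$$
Fatou's lemma gives $\mathbb E\varphi(\gamma_k)>0$, a contradiction. ∎

## 5. Proof of Theorem 1

We now control all differences of heights near the edge. It remains to control the absolute height.

Fix a sequence as in Theorem 1. From now on constants may depend on this sequence. For $s\in[\frac12,1]$, let $\mathbb P_s$ be the model with $\lambda_1=\lambda$ replaced by $s\lambda$, and with the other tilts unchanged. Under every $\mathbb P_s$ we define $Y$ by (1), with the same $\ell$ and $\tau$ and the same centring $\mathbb E_1X_1(0)$.

Any convergent choice $s=s_N$ gives an admissible sequence. By passing to subsequences, the moment bounds of Proposition 6 therefore hold uniformly in $s$. Set
$$\psi(s)=\mathbb E_sY_1(0),\qquad c_s(t)=\operatorname{Cov}_s\big(Y_1(0),Y_1(t)\big).$$
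Then $\psi(1)=0$, and $c_s\ge0$ by FKG. Differentiating in $s$ and using $\lambda\ell\tau=1$ gives
$$-\psi'(s)=\frac1\tau\sum_{t=0}^{T-1}c_s(t/\tau).\tag{6}$$

### 5.1. The two-sided comparison

By (Mon), $\mathbb P_{s'}\preceq\mathbb P_s$ whenever $s\le s'$. We claim that for $k<n$,
$$\mathbb E_1Y_{k+1}(0)\ \le\ \mathbb E_sY_{k+1}(0)\ \le\ \mathbb E_1Y_k(0).\tag{7}$$

Only the second inequality needs proof. Let $\mathbb Q$ be the model with $n-1$ lines $y_1,\dots,y_{n-1}$ and tilts $\lambda_1,\dots,\lambda_{n-1}$.

Under $\mathbb P_s$, the law of $(X_2,\dots,X_n)$ is $\mathbb Q$ reweighted by
$$\Phi^+(y)\,\exp\Big(-\sum_{i<n}(\lambda_{i+1}-\lambda_i)\sum_ty_i(t)\Big),$$
where $\Phi^+(y)$ is the partition function of the top line given the others. Both factors are nonincreasing in $y$, because the $U_{r,u}$ are nonincreasing and $\lambda_{i+1}\ge\lambda_i$. So this law lies below $\mathbb Q$.

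Under $\mathbb P_1$, the law of $(X_1,\dots,X_{n-1})$ is $\mathbb Q$ reweighted by the partition function of the bottom line given the others. This is nondecreasing in $y$. So this law lies above $\mathbb Q$, and (7) follows.

Taking $k=1$ in (7) gives $\mathbb E_sY_2(0)\le0$. Proposition 6 then yields
$$0\le\psi(s)\le\mathbb E_sG_1\le C .$$
By (6) and the mean value theorem, for each $\delta\in(0,\frac12]$ there is $s_\delta=s_{\delta,N}\in(1-\delta,1)$ such that
$$\frac1\tau\sum_{t=0}^{T-1}c_{s_\delta}(t/\tau)\le\frac C\delta .\tag{8}$$

### 5.2. Tightness

**Lemma 7.** *For all fixed $k$ and $j$,*
$$\limsup_N\ \sup_{s\in[1/2,1]}\ \sup_{t\in\mathbb R}\ \mathbb E_s|Y_k(t)|^j<\infty .$$

*Proof.* Let $s_*=s_{1/2}$ and $v^2=\operatorname{Var}_{s_*}Y_1(0)$. For $0\le t\le1$, Lemma 4(b) and Cauchy–Schwarz give $c_{s_*}(t)\ge v^2-Cv$. All terms in (8) are nonnegative, so $v^2-Cv\le C$. Hence $v\le C$ and $\mathbb E_{s_*}|Y_1(0)|\le C$.

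For any other $s$, a monotone coupling of $\mathbb P_s$ and $\mathbb P_{s_*}$ gives
$$\mathbb E_s|Y_1(0)|\le\mathbb E_{s_*}|Y_1(0)|+|\psi(s)-\psi(s_*)|\le C .$$
Proposition 6 extends this bound to $Y_k(0)$, and Lemma 4(a) extends it to $Y_k(t)$. Lemmas 2(b) and 3(a) give the higher moments when $\tau t\in\mathbb Z$. Linear interpolation gives them for all $t$. ∎

By Lemmas 4(b) and 7, the ensemble $Y$ is tight under $\mathbb P_{s_N}$ for any choice of $s_N$. Moreover, joint moments converge along every weakly convergent subsequence.

### 5.3. The limit, up to a shift

**Proposition 8.** *If $s_N\to1$, then every limit point $\mathcal Y$ of $Y$ under $\mathbb P_{s_N}$ has the law of $(\mathcal A_k+S)_{k\geq1}$. Here $S$ is a random variable independent of $\mathcal A$, with all moments finite.*

*Proof.* In this case $\alpha_k=1$ for all $k$. Realise the convergence almost surely. By Lemma 4(a), the law of $(\mathcal Y_k(t))_k$ does not depend on $t$. By Proposition 6, this vector is almost surely strictly ordered.

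Fix a block $K$ and an interval $[a,b]$. Let $F$ be a bounded continuous function of the lines in $K$ on $[a,b]$. Let $H$ be a bounded continuous function of finitely many values outside $K\times(a,b)$. Since $T/\tau\to\infty$, the variable $H(Y)$ is $\mathcal F$-measurable for large $N$. Thus
$$\mathbb E[F(Y)H(Y)]=\mathbb E\big[\mathbb E[F(Y)\mid\mathcal F]\,H(Y)\big].$$
Whenever the hypotheses of Lemma 5 hold almost surely with $f_i=\mathcal Y_i$, we can pass to the limit by bounded convergence. The conditional law of $\mathcal Y$ on $K\times[a,b]$, given the rest, is then the law described in that lemma.

The hypotheses hold for $K=\{1,\dots,k'\}$, because $f_0=+\infty$. It follows that $\mathcal Y$ is almost surely strictly ordered at all times. The hypotheses therefore hold for every block $K$.

The function $-(t-a)(b-t)-t^2$ is affine in $t$. Hence $\mathcal L_k(t)=2^{-1/2}(\mathcal Y_k(t)-t^2)$ is Brownian Gibbs. The law of $\mathcal Y_1(t)$ does not depend on $t$, so Theorem A applies. It shows that $\mathcal Y$ has the law of $(\mathcal A_k(t)+S+S't)_{k,t}$.

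Both $\mathcal Y_1(t)/t$ and $\mathcal A_1(t)/t$ tend to $0$ in probability as $t\to\infty$. So $S'=0$. Finally, $S$ has all moments because $\mathcal Y_1(0)$ and $\mathcal A_1(0)$ do. ∎

### 5.4. The two bounds match

Let $\mu_k=\mathbb E\mathcal A_k(0)$. The number of points of $\mathcal A(0)$ above $-x$ has mean asymptotic to $\frac2{3\pi}x^{3/2}$, and variance at most its mean [So]. By Chebyshev's inequality, $\mathbb P(\mathcal A_k(0)\le-x)\le Cx^{-3/2}$ for $x\ge Ck^{2/3}$. Hence $\mu_k\ge-Ck^{2/3}$. Since $\mu_k$ is decreasing,
$$\inf_k\,(\mu_k-\mu_{k+1})=0.\tag{9}$$

**Lemma 9.** *Let $\eta(\delta)=\limsup_N\psi(1-\delta)$. Then $\eta(\delta)\to0$ as $\delta\downarrow0$.*

*Proof.* By a diagonal argument, it suffices to show that $\psi(s_N)\to0$ whenever $s_N\to1$.

The shift $S$ cancels in differences. So Proposition 8 and Lemma 7 give
$$\mathbb E_{s_N}[Y_1(0)-Y_k(0)]\to\mu_1-\mu_k ,$$
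and the same holds under $\mathbb P_1$. By (7) and $\mathbb E_1Y_1(0)=0$,
$$0\le\psi(s_N)\le\mathbb E_{s_N}[Y_1(0)-Y_{k+1}(0)]-\mathbb E_1[Y_1(0)-Y_k(0)].$$
The right side tends to $\mu_k-\mu_{k+1}$. Since $k$ is arbitrary, (9) completes the proof. ∎

### 5.5. The shift is deterministic

Pass to a subsequence along which $Y\Rightarrow\mathcal A+S$ under $\mathbb P_1$. Fix $\delta\in(0,\frac12]$. Couple $Y\sim\mathbb P_1$ with $Y'\sim\mathbb P_{s_\delta}$ so that $Y\le Y'$. By Lemma 4(a), uniformly in $t$,
$$\|Y_1'(t)-Y_1(t)\|_1\le\psi(1-\delta)+C/\ell .$$
Lemma 7 and the interpolation inequality $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$ then give
$$\limsup_N\ \sup_t\,|c_1(t)-c_{s_\delta}(t)|\le C\eta(\delta)^{1/3},\tag{10}$$
with $C$ independent of $\delta$.

By Lemmas 4(b) and 7, the functions $c_1$ are equicontinuous. They converge pointwise to $\operatorname{Var}S+c_{\mathcal A}(t)$, where $c_{\mathcal A}(t)=\operatorname{Cov}(\mathcal A_1(0),\mathcal A_1(t))$.

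Fix $M>0$. For large $N$ we have $M\tau<T$. Keep only the terms with $t<M\tau$ in (8), apply (10), divide by $M$, and let $N\to\infty$. This gives
$$\operatorname{Var}S+\frac1M\int_0^Mc_{\mathcal A}(t)\,dt\ \le\ \frac C{\delta M}+C\eta(\delta)^{1/3}.$$

The function $c_{\mathcal A}$ is continuous and positive definite. By Bochner's theorem, its average over $[0,M]$ converges as $M\to\infty$ to the mass of its spectral measure at $0$, which is nonnegative. Therefore $\operatorname{Var}S\le C\eta(\delta)^{1/3}$. Letting $\delta\downarrow0$ and using Lemma 9, we get $\operatorname{Var}S=0$.

Since $\mathbb E_1Y_1(0)=0$, the constant is $S=-\mathbb E\mathcal A_1(0)$. So every limit point of $Y$ has the law of $\mathcal A-\mathbb E\mathcal A_1(0)$. Tightness gives the weak convergence. Lemma 7 gives the convergence of moments, including (2). This proves Theorem 1. ∎
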